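\documentclass[11pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newcommand{\Zz}{\mathbb Z}
\newcommand{\Qq}{\mathbb Q}
\newcommand{\Rr}{\mathbb R}
\newcommand{\Cc}{\mathbb C}
\newcommand{\Aa}{\mathbb A}
\newcommand{\Ff}{\mathbb F}
\newcommand{\Hh}{\mathbb H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cW}{\mathcal W}
\newcommand{\fA}{\mathfrak A}
\newcommand{\ind}{\mathbf 1}
\newcommand{\lle}{\preccurlyeq}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}
\newcommand{\smat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\nrd}{nrd}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
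\newtheorem*{thm*}{Theorem}
\newtheorem{mainthm}{Main Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}

\title{Sup-norms of GL(2) newforms of arbitrary level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the sup-norm of a Hecke--Maass newform with trivial nebentypus, eigenvalue $\lambda$ and arbitrary level $N=q^2D$, where $D$ is squarefree. We prove the bound $(N\lambda)^{\epsilon}\lambda^{5/24}q^{5/12}D^{1/3}$, both on $\Gamma_0(N)\backslash\Hh$ and on compact Shimura curves. For every square level this is $(\lambda N)^{5/24+\epsilon}$, which saves a power over the local bound $(\lambda N)^{1/4}$ with the exponent of Iwaniec and Sarnak. Such a saving in the level was known in the depth aspect \cite{HS20, AT}. Our bound is uniform in the primes dividing $N$, and covers the case $N=p^2$. The proof uses amplification. Its main input is square root cancellation in the matrix coefficients of the local newvector, with a constant independent of the prime. The same estimate controls the Fourier expansion near the cusps.
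\end{abstract}
\maketitle

\section{Introduction}

We start with the sup-norm problem in its classical form. A newform will mean a cuspidal Hecke--Maass newform $f$ of weight $0$, level $N$ and trivial nebentypus. We write its Laplace eigenvalue as $\lambda=\frac14+t^2$ and put $T=2+|t|$. We factor the level as
$$N=q^2D,\qquad D\text{ squarefree}.$$
The integers $q$ and $D$ need not be coprime. We normalize $f$ to have $L^2$-norm $1$ for the invariant \emph{probability} measure on $\Gamma_0(N)\backslash\Hh$. The problem is to bound
$$\|f\|_\infty=\sup_{z\in\Hh}|f(z)|$$
in terms of $N$ and $T$.

For $N=1$, H.~Iwaniec and P.~Sarnak \cite{IS95} used amplification to prove $\|f\|_\infty\ll T^{5/12+\epsilon}$. For squarefree $N$ the first saving in the level is due to V.~Blomer and R.~Holowinsky \cite{BH10}. The exponent $1/3$ was reached by G.~Harcos and N.~Templier \cite{HT13}, and was made uniform in $T$ in \cite{Te15}. For general levels A.~Saha \cite{Sa17} proved the following.

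\begin{thm*}[Saha]
For every newform $f$ of level $N=q^2D$ and every $\epsilon>0$,
$$\|f\|_\infty\ll_\epsilon (NT)^{\epsilon}\,T^{5/12}q^{1/2}D^{1/3}.$$
\end{thm*}

For square $N$ the level dependence here is $N^{1/4}$. This has been improved to $N^{5/24}$ when $N$ is a high power of a fixed prime. Y.~Hu and A.~Saha \cite{HS20} did so on compact quotients, and E.~Assing and R.~Toma \cite{AT} proved $\|f\|_\infty\ll_{p,\epsilon}(\lambda N)^{5/24+\epsilon}$ on $\Gamma_0(N)\backslash \Hh$ for $N=p^{4n}$. These arguments rest on $p$-adic stationary phase or microlocalization and lose powers of $p$. They give no saving for $N=p^2$, and to our knowledge that case has remained open. In this article we treat all levels at once.

\subsection{Trivial bound}
The pre-trace formula of level $N$ gives $|f(z)|\ll (NT)^{1/2+\epsilon}$ away from the cusps. A suitable translate of $f$ generates a representation of $\GL_2(\widehat\Zz)$ whose dimension is only about $qD$. As observed by S.~Marshall \cite{Ma16}, this leads to the \emph{local bound}
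$$|f(z)|\ll (qDT)^{1/2+\epsilon},$$
again away from the cusps. It makes no use of the Hecke operators at unramified primes, and it is the bound to be improved. Saha's theorem saves a power of $T$ and of $D$ over it, but nothing in $q$. We prove two theorems.

\begin{mainthm}\label{mt1}
Let $f$ be a newform of level $N=q^2D$, with $D$ squarefree. For every $\epsilon>0$,
$$\|f\|_\infty\ll_\epsilon (NT)^{\epsilon}(qT)^{5/12}D^{1/3}.$$
In particular, $\|f\|_\infty\ll_\epsilon(\lambda N)^{5/24+\epsilon}$ whenever $N$ is a square.
\end{mainthm}

\begin{mainthm}\label{mt2}
Let $B$ be an indefinite quaternion division algebra over $\Qq$, and let $N=q^2D$ be coprime to its discriminant. Let $f$ be a non-constant Hecke--Maass newform on the Shimura curve of an Eichler order of level $N$ in $B$, normalized as above. For every $\epsilon>0$,
$$\|f\|_\infty\ll_{B,\epsilon} (NT)^{\epsilon}(qT)^{5/12}D^{1/3}.$$
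\end{mainthm}

\begin{rmk}
We comment on the scope of these results and on the origin of the methods.
\begin{enumerate}
\item Main Theorem \ref{mt1} improves Saha's theorem by the factor $q^{1/12}$. For squarefree $N$ it is the bound of \cite{Te15}. In that case I.~Khayutin, P.~Nelson and R.~Steiner \cite{KNS24} obtained the better level dependence $N^{1/4+\epsilon}$ by a different method.

\item Some hypothesis on the nebentypus is necessary. Templier \cite{Te14} found newforms of square level and primitive nebentypus with $\|f\|_\infty\gg N^{1/4-\epsilon}$.

\item Put $L=(qT)^{1/4}D^{1/2}$, and suppose that $\sum|\lambda_f(\ell)|\gg L(NT)^{-\epsilon}$, the sum being over unramified primes $\ell\in[L,2L]$. Then the proof gives $(NT)^{O(\epsilon)}(qT)^{3/8}D^{1/4}$; take $r=1$ in \eqref{ampl}.

\item The twist of a fixed form by the Legendre symbol modulo $p$ is a newform of level $p^2$. Its Fourier expansion is a sum of the kind estimated by \'E.~Fouvry, E.~Kowalski and Ph.~Michel \cite{FKM15}, who combine amplification with square root cancellation in correlation sums indexed by $\PGL_2(\Ff_p)$. The matrix coefficients of \S\ref{matcoef} take the place of those correlation sums.

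\item The use of a matrix coefficient of the newvector as a test function goes back to \cite{Ma16, Sa17}, and the use of its decay to \cite{HS20}. Decompositions of the newvector into eigenvectors of a congruence subgroup appear in \cite{Ne18, AT}. Counting through the successive minima of an order is in the spirit of \cite{Sa20, KNS24}.

\item The new ingredients are a decay estimate with an absolute constant (Proposition \ref{decay}), a positive definite cut-off that removes the terms close to the Atkin--Lehner element (Lemma \ref{cutoff}), and a bound near the cusps that needs no pointwise information on ramified Whittaker functions (Proposition \ref{cusp}).
\end{enumerate}
\end{rmk}

\section{Notations and preliminaries on automorphic forms}

We prove the two theorems together. Thus $B$ is either $M_2(\Qq)$ or the algebra of Main Theorem \ref{mt2}. We write $d_B$ for its discriminant, $\nrd$ and $\tr$ for the reduced norm and trace, $B^0$ for the subspace of trace zero, and $G=B^\times/Z$ with $Z$ the centre. Implied constants may depend on $B$ and $\epsilon$. We put $e(x)=e^{2\pi ix}$ and
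$$X=qT,$$
and $U\lle V$ means that $U\ll_\epsilon (NT)^\epsilon V$ for every $\epsilon>0$.

\subsection{Subgroups}
Fix a maximal order $\mathcal O$, equal to $M_2(\Zz)$ in the split case. Identify $B\otimes\Rr$ with $M_2(\Rr)$, and $\mathcal O_p$ with $M_2(\Zz_p)$ for $p\nmid d_B$. We write $E_{ij}$ for the elementary matrices and
$$n(x)=\mat1x01,\qquad \bar n(x)=\mat10x1,\qquad a(x)=\mat x001.$$
For $s\mid q$ define
$$\cR[s]_p=\left\{\mat abcd\in M_2(\Zz_p): s\mid b,\ sD\mid c\right\}\quad(p\nmid d_B),\qquad \cR[s]_p=\mathcal O_p\quad(p\mid d_B),$$
and $\widehat\cR[s]=\prod_p\cR[s]_p$. We abbreviate $\cR_p=\cR[1]_p$ and $\widehat\cR=\widehat\cR[1]$. Then $\cR=B\cap\widehat\cR$ is an Eichler order of level $D$. We put $K=\widehat\cR^\times$. For $p\nmid d_B$ we write
$$k=v_p(q),\qquad \iota=v_p(D)\in\{0,1\},\qquad w_p=\mat01{p^\iota}0.$$
The element $w_p$ normalizes $\cR_p$.

By strong approximation, every point of $[G]=G(\Qq)\backslash G(\Aa)$ has a representative
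\begin{equation}\label{point}
g=(g_\infty,\kappa),\qquad g_\infty\in\SL_2(\Rr),\quad\kappa\in K.
\end{equation}

\subsection{Measures}
The groups $K$, $\SO(2)$ and $\Zz_p^\times$ have volume $1$, and $\Hh$ carries the hyperbolic measure. The volume of $[G]$ is then $\ll\prod_{p\mid D}(p+1)\lle D$.

\subsection{Newforms}
Let $\pi=\otimes_v\pi_v$ be the representation generated by $f$. Let $\phi$ be the adelic lift of $f$, translated on the right by $a(q)$ at the primes dividing $q$. Then $\|\phi\|_\infty=\|f\|_\infty$, and $\phi$ has norm $1$ for the probability measure on $[G]$. It is a pure tensor $\otimes\phi_v$ of unit vectors, and it is fixed by $\widehat\cR[q]^\times$.

We use the following facts from newvector theory \cite{AL70, Ca73}, written for the translated vector. For $p\nmid d_B$ we have the Atkin--Lehner relation
\begin{equation}\label{AL}
\pi_p(w_p)\phi_p=\pm\phi_p .
\end{equation}
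For $p\mid q$ we have
\begin{equation}\label{vanish}
\sum_{z\bmod p}\pi_p\big(n(p^{k-1}z)\big)\phi_p=0,\qquad \sum_{z\bmod p}\pi_p\big(\bar n(p^{k+\iota-1}z)\big)\phi_p=0.
\end{equation}
Indeed, the second sum is the trace of the newvector to a smaller level, and the first follows from it by \eqref{AL}. Finally, in an irreducible generic representation of $\GL_2(\Qq_p)$, the vectors on which $K_0(p^n)$ acts through the central character of the lower right entry form a space of dimension at most $n+1$.

\begin{lemma}\label{dim}
The span $\cW$ of the $K$-translates of $\phi$ has dimension $\lle q$.
\end{lemma}

\begin{proof}
Only the primes $p\mid q$ contribute. The group $1+p^k\cR_p$ is normal in $\cR_p^\times$ and fixes $\phi_p$, so it is enough to bound the dimension of its fixed space. The diagonal units act on that space through characters $\chi(a/d)$ with $\chi$ defined modulo $p^k$. After translating by $a(q)^{-1}$ and twisting by $\chi^{-1}\circ\det$, the $\chi$-eigenspace consists of vectors on which $K_0(p^{2k+\iota})$ acts by $\chi^{-2}(d)$. So the fixed space has dimension at most $(2k+2)p^k$.
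\end{proof}

\subsection{Whittaker model}
Let $B=M_2(\Qq)$. Then
\begin{equation}\label{whit}
\phi(g)=c_\phi\sum_{m\in\Qq^\times}\prod_vW_v(a(m)g_v),
\end{equation}
where $W_v$ is the Whittaker function of $\phi_v$ for the standard additive character. For $p\nmid N$ we normalize it so that $W_p(a(p^r))=\lambda_f(p^r)p^{-r/2}$ for $r\geq0$; it vanishes for $r<0$. For $v\mid N\infty$ we take $W_v$ to be a unit vector for the invariant inner product $\int W(a(x))\overline{W'(a(x))}\,d^\times x$. We have
\begin{equation}\label{RS}
|c_\phi|\lle1,\qquad \sum_{(n,N)=1}\frac{\lambda_f(n)^2}{n^{1+\epsilon}}\ll_\epsilon(NT)^{\epsilon}.
\end{equation}
The first bound follows from the Rankin--Selberg formula for the norm \cite[\S2.2]{MV10} and the lower bound for $L(1,\pi,\mathrm{Ad})$ in \cite{HL94}. For the second see \cite{Li10}.

Put $u=2\pi|x|$. Then $|W_\infty(a(x))|^2\asymp\cosh(\pi t)\,uK_{it}(u)^2$. The standard bounds for the $K$-Bessel function (see \cite{Te15}) give
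\begin{equation}\label{bessel}
|W_\infty(a(x))|^2\ll\begin{cases}T^{1/2}\big(T^{1/3}+|u-T|\big)^{-1/2}&\text{if }u\leq 2T,\\ \exp(-u/3)&\text{if }u>2T.\end{cases}
\end{equation}

\subsection{Hecke operators}
For $m$ coprime to $Nd_B$, let $T_m$ be the operator on $L^2([G])$ given by $m^{-1/2}$ times the indicator function of $Z(\Aa_f)\{x\in\widehat\cR:\nrd x\in m\widehat\Zz^\times\}$. These operators are self-adjoint and satisfy
$$T_m\phi=\lambda_f(m)\phi,\qquad T_mT_n=\sum_{d\mid(m,n)}T_{mn/d^2}.$$
In particular $\lambda_f(\ell)^2-\lambda_f(\ell^2)=1$ for primes $\ell\nmid Nd_B$.

\subsection{Some results on counting lattice points}\label{latt}
Fix $g$ as in \eqref{point}. For $x\in B^0\otimes\Rr$ and $0<\delta\leq1$, define coordinates and a norm by
$$g_\infty^{-1}xg_\infty=\mat{x_2}{x_3+x_1}{x_3-x_1}{-x_2},\qquad |x|_\delta^2=x_1^2+\delta^{-2}(x_2^2+x_3^2).$$
We have $\nrd x=x_1^2-x_2^2-x_3^2$, so $|\nrd x|\leq|x|_\delta^2$. The \emph{height} of $g$ is
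$$y=\max\{|\nu|_1^{-1}:\nu\in\cR\text{ nilpotent},\ \nu\neq0\},$$
with $y=0$ if $B$ is a division algebra. For $s\mid q$ put
$$\Lambda_s=B^0\cap\kappa\widehat\cR[s]\kappa^{-1}\subseteq\cR,\qquad \rho=s/\delta .$$

Suppose that $x\in\Lambda_s$ is nilpotent. At a prime $p\mid s$ write $\kappa^{-1}x\kappa=\smat abc{-a}$. Then $a^2=-bc$, so $s\mid a$. Also $x_1^2=x_2^2+x_3^2$. Hence
\begin{equation}\label{nilp}
x/s\in\cR\qquad\text{and}\qquad |x|_\delta\geq 2^{-1/2}\rho\,|x/s|_1 .
\end{equation}

\begin{lemma}[Counting elements of trace zero]\label{count}
For $Y\geq1$,
$$\#\{x\in\Lambda_s:|x|_\delta\leq Y\}\ll Y+\frac{Y^2}{\rho}\big(D^{-1/2}+y\big)+\frac{Y^3}{\rho^2D}.$$
\end{lemma}

\begin{proof}
Let $\mu_1\leq\mu_2\leq\mu_3$ be the successive minima of $\Lambda_s$ for $|\cdot|_\delta$. The count is
$$\ll1+\frac Y{\mu_1}+\frac{Y^2}{\mu_1\mu_2}+\frac{Y^3}{\mu_1\mu_2\mu_3}.$$
The lattice $\Lambda_s$ has index $s^2D$ in $B^0\cap\mathcal O$, and conjugation by $g_\infty$ preserves volume. So $\mu_1\mu_2\mu_3\asymp\rho^2D$. A non-zero $x\in\Lambda_s$ has $|x|_\delta\geq1$ if $\nrd x\neq0$, and $|x|_\delta\gg\rho/y$ otherwise, by \eqref{nilp}. So $1/\mu_1\ll1+y/\rho$. It remains to prove
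\begin{equation}\label{mu12}
\frac1{\mu_1\mu_2}\ll\frac{D^{-1/2}+y}{\rho}.
\end{equation}

Let $x,x'\in\Lambda_s$ be independent vectors of norms $\mu_1,\mu_2$, and put $\nu=xx'-x'x$. This is non-zero, since a non-zero element of $B^0$ commutes only with its multiples in $B^0$. At each $p\nmid d_B$, the diagonal entries of $\kappa^{-1}\nu\kappa$ are divisible by $s^2D$, and the other two entries by $s$ and $sD$. Hence $s^2D\mid\nrd\nu$. The coordinates of $\nu$ are $\pm2(x_ix_j'-x_jx_i')$, and each of these is $\ll\delta\mu_1\mu_2$. If $\nrd\nu\neq0$ we conclude that $\mu_1\mu_2\gg\rho D^{1/2}$.

If $\nrd\nu=0$, then $\nu$ is nilpotent. It is orthogonal to $x$ and $x'$ for the form $\nrd$, so these two vectors span the plane $\nu^\perp$, whose radical is $\Qq\nu$. Choose a basis $\nu_0,x_0$ of $\Lambda_s\cap\nu^\perp$ with $\nu_0\in\Qq\nu$. The form has no isotropic plane, so $\nrd x_0$ is a non-zero integer. For every real $r$ we get
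$$|x_0+r\nu_0|_\delta^2\geq|\nrd(x_0+r\nu_0)|=|\nrd x_0|\geq1 .$$
The covolume of $\Lambda_s\cap\nu^\perp$ is therefore at least $|\nu_0|_\delta\gg\rho/y$. It is at most $\mu_1\mu_2$, and \eqref{mu12} follows.
\end{proof}

\begin{lemma}[Counting nilpotent elements]\label{countnil}
For $Y\geq1$, the number of non-zero nilpotent $x\in\Lambda_s$ with $|x|_\delta\leq Y$ is
$$\ll (DY)^{\epsilon}\,\frac Y\rho\big(D^{-1}+y\big).$$
\end{lemma}

\begin{proof}
We may assume $B=M_2(\Qq)$. Up to sign, the nilpotent elements that are primitive in $\cR$ are
$$\nu=\frac Dd\mat{-uw}{u^2}{-w^2}{uw},\qquad (u,w)=1,\quad d=(D,w).$$
They satisfy $|\nu|_1\asymp(D/d)\,\|g_\infty^{-1}\binom uw\|^2$. For fixed $d$, the vector $(u,w)$ is primitive in the lattice $\Zz\times d\Zz$. A planar lattice of covolume $d$ has $O(1+r^2/d)$ primitive vectors of length at most $r$. So there are $\ll D^\epsilon(1+V/D)$ primitive $\nu$ with $|\nu|_1\leq V$, and none if $V<1/y$.

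By \eqref{nilp} it is enough to count the non-zero multiples of these $\nu$ whose norm $|\cdot|_1$ is at most $Y'=2Y/\rho$. Their number is
$$\ll D^\epsilon\sum_{V}\frac{Y'}{V}\Big(1+\frac VD\Big)\ll D^\epsilon Y'\Big(y+\frac{\log(2+Yy)}{D}\Big),$$
where $V$ runs over powers of $2$ in $[1/y,2Y']$. Since $\log(2+Yy)\leq\log(2+Y)+y$, the lemma follows.
\end{proof}

\section{Preliminaries on matrix coefficients}\label{matcoef}

In this section we fix a prime $p\mid q$, so that $k\geq1$. We write $v=\phi_p$, and $gv$ for $\pi_p(g)v$. We study
$$\Phi_p(g)=\langle gv,v\rangle,\qquad g\in\cR_p^\times .$$
All implied constants in this section are absolute.

\subsection{Character sums}
We need two consequences of Weil's theorem. The first is the bound $|S(m,n;p)|\leq2\sqrt p$ for Kloosterman sums with $(m,n)\not\equiv(0,0)$.

For the second, let $p$ be odd and let $\eta$ be the Legendre symbol. Let $C$ be either $\Ff_p^\times$ or the group of elements of norm one in $\Ff_{p^2}$. For every character $\chi$ of $C$ and every $\theta\in\Ff_p\setminus\{\pm2\}$,
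\begin{equation}\label{weil}
\Big|\sum_{u\in C}\chi(u)\,\eta(u+u^{-1}+\theta)\Big|\leq2\sqrt p .
\end{equation}
See \cite{Ka93}. The summand comes from a tame sheaf of rank one on the projective line minus four points. The sheaf is geometrically non-trivial because it is ramified at the two simple zeros of $u+u^{-1}+\theta$.

\subsection{Correlation sums for $\PGL_2(\Ff_p)$}

\begin{lemma}\label{finite}
Let $v$ be a unit vector in a unitary representation of $\PGL_2(\Ff_p)$. Suppose that $v$ is fixed by the diagonal torus, and that $\sum_zn(z)v=\sum_z\bar n(z)v=0$. If $g=\smat abcd$ is not diagonal and $ad\neq0$, then $\langle gv,v\rangle\ll p^{-1/2}$.
\end{lemma}

\begin{proof}
We may assume that $p$ is odd. By torus invariance, $\langle n(z)v,v\rangle$ is the same for all $z\neq0$. It therefore equals $-1/(p-1)$, and likewise for $\bar n(z)$. This settles the case $bc=0$. From now on $abcd\neq0$.

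Decompose the representation orthogonally into irreducibles. Each component of $v$ satisfies the same hypotheses up to scaling, so we may assume that the representation is irreducible. It is neither the trivial nor the Steinberg representation. Indeed, the torus invariant functions on $\mathbb P^1(\Ff_p)$ are spanned by the constants and the indicator functions of $0$ and $\infty$, and each of these is fixed by all $n(z)$ or by all $\bar n(z)$, hence orthogonal to $v$.

So $v$ lies in a representation $\sigma$ attached to a non-trivial character $\chi$ of one of the groups $C$: a full principal series if $C=\Ff_p^\times$, and a cuspidal representation otherwise. We use two standard properties of $\sigma$ (see \cite{PS83}). Its torus invariant vectors form a line. For non-scalar $h$ we have $|\tr\sigma(h)|\leq2$, and, with a sign depending only on $C$,
$$\tr\sigma(h)=\pm\sum_{\substack{u\in C\\ s_u=(\tr h)^2/\det h}}\chi(u),\qquad s_u:=u+u^{-1}+2,$$
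provided $(\tr h)^2/\det h\notin\{0,4\}$. The first property gives
$$\langle gv,v\rangle=\frac1{p-1}\sum_{z\in\Ff_p^\times}\tr\sigma(g\,a(z)).$$

Put $\Delta=\det g$ and $\xi=ad/\Delta\notin\{0,1\}$. The matrix $h=g\,a(z)$ is not scalar, and $(\tr h)^2/\det h=(az+d)^2/(z\Delta)$. For $s\neq0$, the equation $(az+d)^2=sz\Delta$ has discriminant $\Delta^2s(s-4\xi)$, so it has $1+\eta(s(s-4\xi))$ solutions $z\in\Ff_p^\times$. Hence
$$\sum_{z\in\Ff_p^\times}\tr\sigma(g\,a(z))=\pm\sum_{u\in C}\chi(u)\big(1+\eta(s_u)\eta(s_u-4\xi)\big)+O(1).$$
The sum of $\chi(u)$ vanishes. For $u\neq-1$, the number $\eta(s_u)$ is the value at $u$ of the quadratic character of $C$. This follows from $s_u=(1+u)^2/u$ if $C=\Ff_p^\times$, and from $s_u=(1+u)(1+\bar u)$ and $u=(1+u)/(1+\bar u)$ otherwise. We conclude by \eqref{weil} with $\theta=2-4\xi\neq\pm2$.
\end{proof}

\subsection{Size of the matrix coefficient}

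\begin{prop}[Square root cancellation]\label{decay}
Let $g=\smat abcd\in\cR_p^\times$ with $ad\in\Zz_p^\times$. Let $i\leq k$ be maximal such that $g\in\cR[p^i]_p$. Then
$$\Phi_p(g)\ll p^{-(k-i)/2}.$$
\end{prop}

\begin{proof}
Put $j=k-i$. We may assume $j\geq1$. Let
$$\fA=\cR[p^i]_p,\qquad H=E_{11},\qquad E=p^iE_{12},\qquad F=p^{i+\iota}E_{21}.$$
The order $\fA$ is spanned by $E$, $F$ and the diagonal matrices. The groups $U_r=1+p^r\fA$, for $r\geq1$, are normal in $\fA^\times$, and $U_j$ fixes $v$. We work in the unitary representation of $\fA^\times$ on the $U_j$-fixed vectors of $\pi_p$. Write
$$b=p^ib_0,\qquad c=p^{i+\iota}c_0,\qquad \Delta=\det g.$$
By the maximality of $i$, at least one of $b_0,c_0$ is a unit.

\medskip\noindent\textbf{Case 1:} $j=1$ and $2i+\iota=0$. Then $\fA=M_2(\Zz_p)$, and Lemma \ref{finite} applies by \eqref{vanish}.

\medskip\noindent\textbf{Case 2:} $j=1$ and $2i+\iota\geq1$. Now $EF$ and $FE$ lie in $p\fA$, so $1+E$ and $1+F$ commute and have order $p$ modulo $U_1$. Write $v=\sum v_{\alpha,\beta}$ with $\alpha,\beta\in\Ff_p$, where these two elements act on $v_{\alpha,\beta}$ by $e(\alpha/p)$ and $e(\beta/p)$. By \eqref{vanish} only pairs with $\alpha\beta\neq0$ occur. For a unit $u$, the element $a(u)$ fixes $v$ and sends $v_{\alpha,\beta}$ to $v_{\alpha/u,u\beta}$. So $\|v_{\alpha,\beta}\|$ depends only on $\alpha\beta$. Since
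$$g=\bar n(c/a)\,n(ab/\Delta)\mat a00{\Delta/a},$$
the number $\Phi_p(g)$ is a convex combination of the numbers $S(ab_0/\Delta,uc_0/a;p)/(p-1)$ with $u\in\Ff_p^\times$. Each of them is $\ll p^{-1/2}$.

\medskip\noindent\textbf{Case 3:} $j\geq2$. Put $m=\lfloor j/2\rfloor$. The group $U_{j-m}/U_j$ is abelian, and its characters are
$$1+p^{j-m}x\longmapsto e(\tau(x)/p^m),\qquad \tau\in\mathrm{Hom}(\fA,\Zz/p^m\Zz).$$
The element $g$ maps the $\tau$-eigenspace to the $g\tau$-eigenspace, where $(g\tau)(x)=\tau(g^{-1}xg)$. Write $v=\sum v_\tau$, and say that $\tau$ \emph{occurs} if $v_\tau\neq0$.

If $\tau$ occurs, it vanishes on diagonal matrices, since the diagonal units fix $v$. It is then determined by $\alpha=\tau(E)$ and $\beta=\tau(F)$. Both are units, by \eqref{vanish}. As in Case 2, $\|v_\tau\|$ depends only on $\alpha\beta$.

Let $\mathcal S$ be the set of $\tau$ such that both $\tau$ and $\tau'=g\tau$ occur, and write $\alpha',\beta'$ for the parameters of $\tau'$. Then
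\begin{equation}\label{split}
\Phi_p(g)=\sum_{\tau\in\mathcal S}\langle gv_\tau,v_{\tau'}\rangle .
\end{equation}
We compute
$$g^{-1}Hg=\frac1\Delta\mat{ad}{bd}{-ac}{-bc},\qquad gHg^{-1}=\frac1\Delta\mat{ad}{-ab}{cd}{-bc}.$$
For $\tau\in\mathcal S$ we have $\tau(g^{-1}Hg)=\tau'(gHg^{-1})=0$, that is,
\begin{equation}\label{match}
b_0d\,\alpha\equiv ac_0\,\beta,\qquad ab_0\,\alpha'\equiv c_0d\,\beta'\pmod{p^m}.
\end{equation}
So $\mathcal S$ is empty unless $b_0$ and $c_0$ are both units, and in that case \eqref{match} determines $\beta/\alpha$ and $\beta'/\alpha'$. There are at least $p^m/2$ pairs of units with a given product, and at most four of them have a given ratio. Therefore
\begin{equation}\label{mass}
\sum_{\tau\in\mathcal S}\|v_\tau\|^2\leq8p^{-m},\qquad\sum_{\tau\in\mathcal S}\|v_{\tau'}\|^2\leq8p^{-m}.
\end{equation}
By Cauchy--Schwarz, $|\Phi_p(g)|\leq8p^{-m}$. This is enough if $j$ is even or $p=2$.

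Let $j=2m+1$ and $p$ be odd. By \eqref{split} and \eqref{mass}, it suffices to prove that
\begin{equation}\label{heis}
|\langle gv_\tau,v_{\tau'}\rangle|\leq p^{-1/2}\|v_\tau\|\,\|v_{\tau'}\|\qquad(\tau\in\mathcal S).
\end{equation}
Since $[U_m,U_{j-m}]\subseteq U_j$, the group $U_m$ preserves every eigenspace. Its element $\gamma_1=1+p^mH$ fixes $v$, hence every component of $v$. So $\gamma_1$ fixes $v_{\tau'}$, and $\gamma_2=g\gamma_1g^{-1}\in U_m$ fixes $gv_\tau$.

The commutator of $\gamma_1$ and $\gamma_2$ is congruent to $1+p^{2m}[H,gHg^{-1}]$ modulo $U_j$. It acts on the $\tau'$-eigenspace by the scalar $e(\tau'([H,gHg^{-1}])/p)$. By \eqref{match},
$$\tau'([H,gHg^{-1}])=-\frac{ab_0\alpha'+c_0d\beta'}{\Delta}=-\frac{2ab_0\alpha'}{\Delta},$$
which is a unit. So this scalar is a primitive $p$-th root of unity. The vectors $\gamma_1^rgv_\tau$, for $0\leq r<p$, are thus eigenvectors of $\gamma_2$ with distinct eigenvalues, and they are mutually orthogonal. They all have the same inner product with $v_{\tau'}$. Bessel's inequality gives \eqref{heis}.
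\end{proof}

\begin{cor}\label{unip}
For $\kappa\in\cR_p^\times$ and $z\in\Zz$,
$$\Phi_p(\kappa^{-1}n(z)\kappa)\ll (z,p^k)^{1/2}p^{-k/2}.$$
\end{cor}

\begin{proof}
Write $g=\kappa^{-1}n(z)\kappa=1+z\nu$, with $\nu=\smat x{b_1}{p^\iota c_1}{-x}$. We have $x^2=-p^\iota b_1c_1$ and $\nu\notin p\cR_p$, so one of $b_1,c_1$ is a unit. If both diagonal entries of $g$ are units, Proposition \ref{decay} applies with $p^i=(z,p^k)$.

Otherwise $\iota=0$, and $|\Phi_p(g)|=|\Phi_p(gw_p)|$ by \eqref{AL}. The diagonal entries of $gw_p$ are units, and its other two entries have sum $2$. Proposition \ref{decay} applies to $gw_p$ with $p^i\leq2$.
\end{proof}

\subsection{A positive definite cut-off}
By \eqref{AL}, the matrix coefficient is also large near $w_p$ when $\iota=0$. The next lemma lets us discard that region.

\begin{lemma}\label{cutoff}
There is a function $\Omega_p:\cR_p^\times\to[0,4]$, locally constant and invariant under the centre, such that $\Omega_p-1$ is positive definite and $\Omega_p\smat abcd=0$ whenever $p\mid ad$.
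\end{lemma}

\begin{proof}
If $\iota=1$, then $ad$ is always a unit and we take $\Omega_p=1$. If $\iota=0$, put
$$\Omega_p=1+\big(\ind_{p\mid b}+\ind_{p\mid c}-\ind_{p\mid a}-\ind_{p\mid d}\big)+\big(\ind_{p\mid b}\ind_{p\mid c}+\ind_{p\mid a}\ind_{p\mid d}\big).$$
The first bracket is the diagonal matrix coefficient of the function $\ind_{\{0\}}-\ind_{\{\infty\}}$ on $\mathbb P^1(\Ff_p)$. The second is the indicator function of a subgroup. So both are positive definite. If $p\nmid ad$, then $\Omega_p=(1+\ind_{p\mid b})(1+\ind_{p\mid c})$. If $p\mid ad$, then $p\nmid bc$ and $\Omega_p=(1-\ind_{p\mid a})(1-\ind_{p\mid d})=0$.
\end{proof}

\section{The pre-trace formula}

\subsection{The kernel function}
For $F\in C_c(G(\Aa))$, let $R(F)$ be the operator of right convolution on $L^2([G])$. It has the continuous kernel
$$\mathcal K_F(g,g')=\sum_{\gamma\in G(\Qq)}F(g^{-1}\gamma g').$$
Let $P_\phi$ be the orthogonal projection onto $\Cc\phi$. Its kernel is $\phi(g)\overline{\phi(g')}/\mathrm{vol}[G]$. A continuous kernel that defines a positive operator is non-negative on the diagonal. So, for $c>0$,
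\begin{equation}\label{pre}
R(F)\geq cP_\phi\quad\Longrightarrow\quad c\,|\phi(g)|^2\leq\mathrm{vol}[G]\;\mathcal K_F(g,g).
\end{equation}

\subsection{The test function}\label{test}
For $\kappa\in K$ put
$$\Phi(\kappa)=\prod_{p\mid q}\Phi_p(\kappa_p),\qquad \Omega(\kappa)=\prod_{p\mid q}\Omega_p(\kappa_p),\qquad h_q=\overline\Phi\,\Omega .$$
The function $h_q$ depends only on the components at the primes dividing $q$, and we use the same formula for any element of $\widehat\cR$ that is a unit at those primes. Proposition \ref{decay} and Lemma \ref{cutoff} give
\begin{equation}\label{hq}
h_q(x)\lle(s/q)^{1/2},\qquad s\text{ the largest divisor of }q\text{ with }x\in\widehat\cR[s].
\end{equation}

At infinity we follow \cite{IS95, Te15}. Let $h_0$ be the Fourier transform of a smooth, even, non-negative function of small support and integral $1$, chosen so that $h_0\geq0$ on $\Rr$. Put $t_0=|\mathrm{Re}\,t|$ and
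$$\widehat h(r)=\big(h_0(r-t_0)+h_0(r+t_0)\big)^2.$$
Then $\widehat h\geq0$ on $\Rr\cup i\Rr$ and $\widehat h(t)\geq1$. Let $h_\infty$ be the point-pair invariant with spherical transform $\widehat h$. In terms of $u(z,z')=|z-z'|^2/(4\,\mathrm{Im}\,z\,\mathrm{Im}\,z')$ it is given by
$$h_\infty(u)=\frac1{4\pi}\int_\Rr P_{-1/2+ir}(1+2u)\,\widehat h(r)\,r\tanh(\pi r)\,dr ;$$
see \cite[\S1.8]{Iw02}. By the Paley--Wiener theorem we may assume that it is supported in $u\leq1$. In that range $P_{-1/2+ir}(1+2u)\ll(1+r^2u)^{-1/4}$, and hence
\begin{equation}\label{hinf}
h_\infty(u)\ll T(1+T^2u)^{-1/4}.
\end{equation}
We view $h_\infty$ as a function on $G(\Rr)$ supported on the identity component.

\subsection{The spectral side}
Let $A$ be a real linear combination of the Hecke operators $T_m$. Write $A\phi=\lambda_A\phi$ and $A^2=\sum_mc_mT_m$. For $g$ as in \eqref{point} put $z=g_\infty i$ and
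$$S(m)=\frac1T\sum_{\substack{\gamma\in\cR\\ \nrd\gamma=m}}\big|h_q(\kappa^{-1}\gamma\kappa)\,h_\infty(u(\gamma z,z))\big| .$$

\begin{prop}\label{spectral}
We have
$$\lambda_A^2\,|\phi(g)|^2\lle XD\sum_m\frac{|c_m|}{\sqrt m}\,S(m).$$
\end{prop}

\begin{proof}
Products of positive definite functions are positive definite. So $\Omega-1$ and $\overline\Phi(\Omega-1)$ are positive definite on $K$, and therefore $R(h_q)\geq R(\overline\Phi)\geq0$.

Let $\phi_0$ be the unit vector of $L^2([G])$ proportional to $\phi$, and let $w\in\cW$. The number
$$\langle R(\overline\Phi)w,w\rangle=\int_K\langle R(x)w,w\rangle\overline{\langle R(x)\phi_0,\phi_0\rangle}\,dx$$
is the squared norm of the projection of $w\otimes\overline{\phi_0}$ onto the $K$-invariants of $\cW\otimes\overline\cW$. The identity of $\cW$ is such an invariant. So this number is at least $|\langle w,\phi_0\rangle|^2/\dim\cW$.

The operators $A^2$, $R(h_\infty)$ and $R(h_q)$ are positive, commute with each other, and preserve $\cW$ and $\cW^\perp$. The first two act on $\cW$ by $\lambda_A^2$ and $\widehat h(t)\geq1$. Their product $R(F)$ therefore satisfies
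$$R(F)\geq\frac{\lambda_A^2}{\dim\cW}P_\phi .$$
An element of $G(\Qq)$ that contributes to the $T_m$-term of $\mathcal K_F(g,g)$ is represented by some $\gamma\in\cR$ with $\nrd\gamma=m$. Hence $\mathcal K_F(g,g)\leq T\sum_m|c_m|m^{-1/2}S(m)$. The proposition follows from \eqref{pre} and Lemma \ref{dim}.
\end{proof}

\section{Strategy and proof of the main theorems}

We bound $\phi(g)$ by amplification when the height $y$ of $g$ is small, and by the Whittaker expansion when it is large. Put
$$\cE(Y)=Y+\frac{Y^2}{X^{1/2}}\big(D^{-1/2}+y\big)+\frac{Y^3}{X^{1/2}D}.$$
We need two estimates, which we prove in \S\ref{geom} and \S\ref{four}.

\begin{prop}\label{geombound}
For $1\leq Y\leq(NT)^{O(1)}$, with $m$ and $n$ coprime to $Nd_B$,
$$\sum_{m\leq Y^2}S(m)\lle Y\cE(Y),\qquad\sum_{n\leq Y}S(n^2)\lle\cE(Y).$$
\end{prop}

\begin{prop}\label{cusp}
If $B=M_2(\Qq)$ and $y\geq1/N$, then
$$|\phi(g)|^2\lle\frac Xy+T^{1/3}q^{1/2}.$$
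\end{prop}

\subsection{The amplifier}
Let $C_0(NT)^{1/12}\leq L\leq(NT)^{O(1)}$, where $C_0$ is a large constant. Let $\mathcal P$ be the set of primes in $[L,2L]$ that do not divide $Nd_B$, so that $|\mathcal P|\gg L/\log L$. Since $\lambda_f(\ell)^2-\lambda_f(\ell^2)=1$, there is $r\in\{1,2\}$ with
$$\sum_{\ell\in\mathcal P}|\lambda_f(\ell^r)|\geq|\mathcal P|/4 .$$
As in \cite{IS95}, we amplify with these primes. Take $A=\sum_{\ell\in\mathcal P}x_\ell T_{\ell^r}$, where $x_\ell=\pm1$ is the sign of $\lambda_f(\ell^r)$. Then $\lambda_A\geq|\mathcal P|/4$, and
$$A^2=|\mathcal P|\,T_1+\ind_{r=2}\sum_{\ell\in\mathcal P}T_{\ell^2}+\sum_{\ell_1,\ell_2\in\mathcal P}x_{\ell_1}x_{\ell_2}T_{(\ell_1\ell_2)^r}.$$
We insert this in Proposition \ref{spectral}. We use the first bound of Proposition \ref{geombound} for $m=1$ and for $m\asymp L^2$, and the second for $m=(\ell_1\ell_2)^2$. This gives
$$L^2|\phi(g)|^2\lle XD\big(L\,\cE(1)+\cE(L)+\ind_{r=2}\,L^{-2}\cE(L^2)\big),$$
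and therefore
\begin{equation}\label{ampl}
|\phi(g)|^2\lle\frac{XD}{L}+L^rX^{1/2}+(XD)^{1/2}+X^{1/2}Dy .
\end{equation}
The choice $L=C_0X^{1/6}D^{1/3}$ is admissible, and it yields
\begin{equation}\label{ampl2}
|\phi(g)|^2\lle X^{5/6}D^{2/3}+X^{1/2}Dy .
\end{equation}

\subsection{Proof of Main Theorem \ref{mt1}}
If $y\leq X^{1/4}D^{-1/2}$, the second term of \eqref{ampl2} is at most $X^{3/4}D^{1/2}$. If $y>X^{1/4}D^{-1/2}$, Proposition \ref{cusp} gives $|\phi(g)|^2\lle X^{3/4}D^{1/2}$. In both cases $|\phi(g)|\lle X^{5/12}D^{1/3}$. \qed

\subsection{Proof of Main Theorem \ref{mt2}}
Here $y=0$ for every $g$, so the theorem is \eqref{ampl2}. \qed

\section{The geometric side}\label{geom}

In this section we prove Proposition \ref{geombound}.

\subsection{Decomposition of the sum}
Let $\gamma$ contribute to $S(m)$, with $m\leq Y^2$, and put
$$x=2\gamma-\tr\gamma\in B^0.$$
Then $\gamma$ is determined by $x$ and $\tr\gamma$. In the coordinates of \S\ref{latt},
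\begin{equation}\label{normeq}
4m=(\tr\gamma)^2+\nrd x,\qquad u(\gamma z,z)=\frac{x_2^2+x_3^2}{4m}.
\end{equation}
Let $s$ be the largest divisor of $q$ with $\kappa^{-1}\gamma\kappa\in\widehat\cR[s]$. Let $\delta\in[1/T,1]$ be the smallest power of $2$ in this interval with $u(\gamma z,z)\leq\delta^2$. By \eqref{normeq} we have $x_2^2+x_3^2\leq4m\delta^2$ and $(\tr\gamma)^2+x_1^2\leq8m$. So
$$x\in\Lambda_s,\qquad |x|_\delta\leq4Y,\qquad|\tr\gamma|\leq3Y.$$
By \eqref{hq} and \eqref{hinf}, the contribution of $\gamma$ to $S(m)$ is
$$\lle\Big(\frac sq\Big)^{1/2}(T\delta)^{-1/2}=\Big(\frac\rho X\Big)^{1/2},\qquad \rho=\frac s\delta\in[1,X].$$
There are $\lle1$ pairs $(s,\delta)$, so we may fix one of them. Since $1\leq\rho\leq X$, Lemma \ref{count} gives
\begin{equation}\label{weighted}
\Big(\frac\rho X\Big)^{1/2}\#\{x\in\Lambda_s:|x|_\delta\leq4Y\}\ll\cE(Y).
\end{equation}

\subsection{The sum over all norms}
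For each $x$ there are $O(Y)$ values of $\tr\gamma$. So \eqref{weighted} gives the first bound of Proposition \ref{geombound}.

\subsection{The sum over square norms}
For $m=n^2$, the first equation of \eqref{normeq} reads
$$(2n-\tr\gamma)(2n+\tr\gamma)=\nrd x .$$

\noindent\textbf{Case 1:} $\nrd x\neq0$. By the divisor bound, $x$ leaves $\lle1$ choices for $\tr\gamma$. By \eqref{weighted} these terms contribute $\lle\cE(Y)$.

\smallskip\noindent\textbf{Case 2:} $x=0$. There are $O(Y)$ such $\gamma$, and they contribute $\lle Y$.

\smallskip\noindent\textbf{Case 3:} $x$ is nilpotent and non-zero. There are $O(Y)$ values of $\tr\gamma$. By Lemma \ref{countnil} these terms contribute
$$\lle Y\Big(\frac\rho X\Big)^{1/2}\frac Y\rho\big(D^{-1}+y\big)\leq\cE(Y).$$

This proves the second bound. \qed

\section{The Whittaker expansion near the cusps}\label{four}

In this section $B=M_2(\Qq)$, and we prove Proposition \ref{cusp}.

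\subsection{Choice of the cusp}
Let $\nu\in\cR$ be nilpotent with $|\nu|_1=1/y$. It is primitive in $\cR$. Choose $\gamma_0\in\GL_2(\Qq)$ with $\gamma_0\nu\gamma_0^{-1}=E_{12}$, and put $g'=\gamma_0g$. Then $\phi(g')=\phi(g)$ and
\begin{equation}\label{conj}
g'^{-1}E_{12}\,g'=g^{-1}\nu g .
\end{equation}

At a prime $p$, the Iwasawa and Bruhat decompositions allow us to write $g'_p$, up to the centre, as $n(x_p)a(y_p)\kappa'_pw_p^{\,j}$ with $\kappa_p'\in\cR_p^\times$ and $j\in\{0,1\}$. The right side of \eqref{conj} is primitive in $\cR_p$, so $y_p$ is a unit. We absorb $a(y_p)$ into $\kappa_p'$. At infinity, $g'_\infty\in Z(\Rr)\,n(\Rr)\,a(y_\infty)\SO(2)$, and \eqref{conj} gives $|y_\infty|\asymp y$.

Put $\Zz_N=\prod_{p\mid N}\Zz_p$ and
$$W_N(x)=\prod_{p\mid N}W_p(a(x_p)\kappa'_p),\qquad x\in\prod_{p\mid N}\Qq_p^\times .$$
The vector $\kappa'_p\phi_p$ is fixed by $1+p^k\cR_p$ if $k\geq1$, and by $\cR_p^\times$ if $k=0$. So $W_N$ is supported in $q^{-1}\Zz_N$, and it is invariant under multiplication by
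$$U=\{x\in\Zz_N^\times:x\equiv1\bmod q\}.$$
For a non-zero integer $n$, let $n'$ be its largest positive divisor coprime to $N$. By \eqref{AL}, \eqref{whit} and \eqref{RS},
$$|\phi(g)|\lle\sum_{n\neq0}\frac{|\lambda_f(n')|}{\sqrt{n'}}\,|W_N(n/q)|\,|W_\infty(a(ny_\infty/q))| .$$
By \eqref{RS}, and since $\prod_{p\mid N}(1-p^{-\epsilon})^{-1}\ll_\epsilon N^\epsilon$, we have $\sum_{n\neq0}\lambda_f(n')^2/(n'|n|^{\epsilon})\ll(NT)^{2\epsilon}$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{CS}
|\phi(g)|^2\ll(NT)^{3\epsilon}\sum_{n\neq0}|n|^\epsilon\,|W_N(n/q)|^2\,|W_\infty(a(ny_\infty/q))|^2 .
\end{equation}

\subsection{The ramified Whittaker function on short intervals}

\begin{lemma}\label{short}
For every real interval $I$ of length $|I|$,
$$\sum_{0\neq n\in I}|W_N(n/q)|^2\lle|I|+q^{1/2}.$$
\end{lemma}

\begin{proof}
For $n\in\Zz/q\Zz$ put
$$P(n)=\int_{n/q+\Zz_N}|W_N(x)|^2\,d^\times x .$$
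For $n\neq0$, the set $(n/q)U$ is contained in $n/q+\Zz_N$ and has volume at least $1/q$. Hence
$$|W_N(n/q)|^2\leq qP(n).$$
The element $n(b)$, with $b\in\Zz$, multiplies $W_N$ by $e(-bn/q)$ on the coset $n/q+\Zz_N$. So the Fourier coefficients of $P$ are matrix coefficients:
$$\widehat P(b):=\sum_{n\bmod q}P(n)e(-bn/q)=\prod_{p\mid q}\Phi_p\big(\kappa_p'^{-1}n(b)\kappa_p'\big).$$
Thus $\widehat P(0)=1$, and $\widehat P(b)\lle(b,q)^{1/2}q^{-1/2}$ by Corollary \ref{unip}. Completing the sum, we get
$$q\sum_{n\in I}P(n)=\sum_{b\bmod q}\widehat P(b)\sum_{n\in I}e(bn/q)\ll|I|+1+\sum_{1\leq|b|\leq q/2}\frac{q}{|b|}|\widehat P(b)|\lle|I|+q^{1/2}.\qedhere$$
\end{proof}

\subsection{Conclusion}
Put $u=2\pi|ny_\infty|/q$. Since $y\geq1/N$, the factor $|n|^\epsilon$ in \eqref{CS} is $\ll N^{2\epsilon}u^\epsilon$.

We split the range $u\leq2T$ dyadically according to the size $V$ of $T^{1/3}+|u-T|$, so that $T^{1/3}\ll V\ll T$. For each $V$, the integer $n$ lies in at most four intervals of length $\ll qV/y$. By \eqref{bessel} and Lemma \ref{short}, this range contributes
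$$\lle\sum_V\Big(\frac TV\Big)^{1/2}\Big(\frac{qV}y+q^{1/2}\Big)\ll\frac{qT}y+T^{1/3}q^{1/2}.$$
We split the range $u>2T$ into intervals of length $1$ in $u$. By the exponential decay in \eqref{bessel} and Lemma \ref{short}, it contributes $\lle q/y+q^{1/2}$. This proves Proposition \ref{cusp}, and completes the proof of both main theorems. \qed

\end{document}
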